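\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{claim}[equation]{Claim}
\newtheorem{definition}[equation]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\sdp}{\mathsf{sdp}}
\newcommand{\mcsp}{\textsf{Max-CSP}}
\newcommand{\mcut}{\textsf{Max-CUT}}
\newcommand{\mdcut}{\textsf{Max-DICUT}}
\newcommand{\mtwosat}{\textsf{Max-2SAT}}
\newcommand{\msat}{\textsf{Max-SAT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Exp}{\mathop{\mathbb{E}}}
\DeclareMathOperator{\tr}{tr}
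\DeclareMathOperator{\Diag}{Diag}

\title{Optimal Approximations for all Max-CSPs in Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that deterministic logarithmic space matches the basic semidefinite program on every \mcsp{}. Fix a finite set of predicates over a finite alphabet, and let $\alpha$ be the integrality ratio of this program. For every $\eps>0$ we give a deterministic $O(\log n)$-space algorithm that outputs an $(\alpha-\eps)$-approximate assignment. Under the Unique Games Conjecture, an $(\alpha+\eps)$-approximation is NP-hard [Raghavendra STOC~2008]. Under that conjecture, therefore, approximating a \mcsp{} to any ratio other than $\alpha$ is either possible in logarithmic space or NP-hard.

In particular, logarithmic space suffices for the ratios $0.878$ for \mcut{}, $0.940$ for \mtwosat{}, and $0.874$ for \mdcut{}. With one pass over the input, the optimal ratios in this space are $1/2$, $\sqrt2/2$, and $4/9$ [Chou, Golovnev, Velusamy FOCS~2020]. To our knowledge, no logarithmic-space algorithm with any number of passes was known to beat $1/2$ for \mcut{}. Our main tool is a solver for sparse semidefinite programs that consists of only $O(\log n)$ local arithmetic steps. We also obtain the optimal ratio for \msat{} with clauses of unbounded length.
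\end{abstract}

\section{Introduction}

An instance of $\mcsp(\cF)$ is a list of constraints on $n$ variables, each applying a predicate from a fixed finite set $\cF$ to a few of the variables. The task is to satisfy as many constraints as possible. The class contains \mcut{}, \mdcut{}, \textsf{Max-$k$SAT}, and Unique Games over a fixed alphabet.

In polynomial time, one algorithm is believed to be the best for all of these problems. Let $\alpha_\cF$ be the integrality ratio of the \emph{basic semidefinite program} (SDP) for $\mcsp(\cF)$. Raghavendra and Steurer~\cite{RS09} round this program with ratio $\alpha_\cF-\eps$, and Raghavendra~\cite{Rag08} proved that ratio $\alpha_\cF+\eps$ is NP-hard under the Unique Games Conjecture (UGC).

This paper asks how much of that approximation survives when the algorithm has only $O(\log n)$ bits of memory. The question has been studied mostly for streaming algorithms. Chou, Golovnev, and Velusamy~\cite{CGV20} found the optimal one-pass ratio for every Boolean \textsf{Max-2CSP}. For \mdcut{} it is $4/9$, about half of what an SDP gives. More passes help only a little. Fei, Minzer, and Wang~\cite{FMW26a,FMW26b} showed that a $p$-pass algorithm needs $\Omega(\sqrt n/p)$ space to beat the integrality ratio of the basic \emph{linear} program. For \mcut{} that ratio is the trivial $1/2$.

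These lower bounds restrict both the memory and the access to the input, and they leave open which restriction is responsible for the loss. A logarithmic-space algorithm cannot store an assignment, let alone a vector for each variable, so the memory is a natural suspect.

\subsection{Our contribution}

We prove that the memory bound costs nothing in the approximation ratio. Our algorithms run in the standard model of logarithmic space: the input is read-only, the output is write-only, and the work tape has length logarithmic in the length of the input.

\begin{theorem}\label{thm:main}
For every finite set $\cF$ of predicates over a finite alphabet and every $\eps>0$, there is a deterministic logarithmic-space algorithm that outputs an $(\alpha_\cF-\eps)$-approximate assignment for every instance of $\mcsp(\cF)$.
\end{theorem}

Theorem~\ref{thm:main} is unconditional. Together with~\cite{Rag08} it gives a dichotomy.

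\begin{corollary}\label{cor:dichotomy}
Assume the UGC. Finding an $\alpha$-approximation for $\mcsp(\cF)$ is possible in deterministic logarithmic space if $\alpha<\alpha_\cF$, and is NP-hard if $\alpha>\alpha_\cF$.
\end{corollary}

\begin{table}[ht]
\centering
\def\arraystretch{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
Problem & One pass & At most $n^{0.49}$ passes & $n^{O(1)}$ passes\\
 & \cite{KK19,CGV20} & \cite{FMW26a,FMW26b} & (this paper)\\ \hline
\mcut{} & $1/2$ & $1/2$ & $0.878\ldots$\\ \hline
\mtwosat{} & $\sqrt2/2$ & $3/4$ & $0.940\ldots$\\ \hline
\mdcut{} & $4/9$ & $1/2$ & $0.874\ldots$\\ \hline
\end{tabular}
\caption{Approximation ratios in small space, up to an additive $\eps$. The first two columns are optimal for polylogarithmic space. The last column is $\alpha_\cF$, which we reach in space $O(\log n)$. Its numerical values come from~\cite{GW95,LLZ02,BHPZ23}.}
\label{table}
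\end{table}

\paragraph{Discussion.}
A logarithmic-space algorithm is a streaming algorithm with polynomially many passes, since each access to the input can be served by one pass. So polynomially many passes are sufficient, and by~\cite{FMW26b} necessary, to move from the linear programming ratio to the SDP ratio in space $O(\log n)$ (Table~\ref{table}). A uniform deterministic logarithmic-space algorithm runs in polynomial time however many passes it makes. Hence it cannot go further unless $\mathsf P=\mathsf{NP}$ or the UGC fails. For \mcut{}, a recent preprint~\cite{OAI26} proves the matching NP-hardness without the conjecture.

Corollary~\ref{cor:dichotomy} contrasts with exact satisfiability, where Boolean CSPs can be complete for $\mathsf L$, $\mathsf{NL}$, $\oplus\mathsf L$, $\mathsf P$, or $\mathsf{NP}$~\cite{ABISV09}. Away from the threshold, approximation leaves no room for the intermediate classes. The same holds for gap problems with fixed completeness and soundness, because our algorithm follows the whole integrality gap curve (Theorem~\ref{thm:curve} and Corollary~\ref{cor:gap}).

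The result extends to \msat{}, whose arity is unbounded. Let $\alpha_k$ be the integrality ratio of the basic SDP for clauses of length at most $k$, and let $\alpha_\infty=\inf_k\alpha_k$.

\begin{theorem}\label{thm:sat}
For every $\eps>0$, there is a deterministic logarithmic-space $(\alpha_\infty-\eps)$-approximation algorithm for \msat{}. Under the UGC, an $(\alpha_\infty+\eps)$-approximation is NP-hard.
\end{theorem}

The constant in the space bound, and so the exponent of the running time, depends on $\cF$ and $\eps$. It is very large, and we do not optimize it.

\subsection{Related Work}

\paragraph{Classical setting.}
SDP rounding for CSPs began with Goemans and Williamson~\cite{GW95}. Steurer~\cite{Ste10} solved the basic SDP approximately in near-linear time, using the matrix multiplicative weights method of Arora and Kale~\cite{AK07}. This method and the parallel solvers for positive SDPs~\cite{JY11,ALO16} run in polylogarithmic depth. They are the closest earlier results that we know. The generic simulation of such an algorithm in small space uses at least $\log^2 n$ bits and superpolynomial time. Approximation in logarithmic and polylogarithmic space has been studied by Tantau~\cite{Tan07} and by Biswas, Raman, and Saurabh~\cite{BRS21}.

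\paragraph{Streaming setting.}
Kapralov and Krachun~\cite{KK19} proved that beating $1/2$ for \mcut{} in one pass takes linear space. The classification of~\cite{CGV20} was extended to sketching algorithms for all CSPs in~\cite{CGSV24}. The basic linear program is now known to give the threshold for one pass and sublinear space~\cite{ABF26,STV26}, as well as for few passes and polylogarithmic space~\cite{FMW26a,FMW26b}. Past that threshold, Fei and Rubinfeld~\cite{FR26} distinguish bipartite graphs from graphs far from bipartite with $O(\log n)$ passes and $O(\sqrt n\log n)$ space.

\subsection{Techniques}

\paragraph{Solving the SDP.}
Matrix multiplicative weights has two nested loops. An outer loop adjusts dual prices at least logarithmically many times, and an inner loop applies a matrix exponential. Recomputing intermediate values on demand costs $\Theta(\log n)$ bits for each outer iteration, and we can afford this only a constant number of times.

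We merge the two loops. Given a sparse symmetric matrix $M$, we run the power iteration for $I+M$ on a matrix of row vectors. After each multiplication we divide row $i$ by a weight $w(i)$, which accumulates the squared lengths that this row has had so far. In the end the weights form a dual solution, and the sum of the Gram matrices forms a primal solution.

The difficulty is that the iteration multiplies matrices that do not commute. Such a product can be small even though every factor has a large eigenvalue, so bounded iterates need not certify anything. We avoid this by never decreasing a weight. After a change of basis the factors then decrease in the semidefinite order, and the norm of such a product is at least $\lambda^T$, where $T$ is the number of factors and $\lambda$ is the top eigenvalue of the last one. Thus $T=O(\log n)$ steps suffice. The use of monotone updates is borrowed from solvers for positive linear programs~\cite{LN93}.

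\paragraph{Logarithmic space.}
Each new entry of the Gram matrix is a rational function of constantly many old entries and weights. The whole computation is therefore an arithmetic \emph{formula} of depth $O(\log n)$. Such formulas can be evaluated exactly in logarithmic space~\cite{BC92,CDL01}.

\paragraph{Putting it all together.}
The remaining steps adapt known ideas. The iteration above gives a solution whose diagonal may be too large by a constant factor. That is enough for an oracle in the primal--dual framework of~\cite{PST95,AK07}, and a constant number of gradient steps then nearly satisfies all the SDP constraints. We round by the variable folding method of~\cite{RS09}, using bounded independence. Sparsity comes from an expander version of Trevisan's degree reduction~\cite{Tre01}.

\subsection{Structure}
Section~\ref{sec:prelim} fixes notation and states the results that we cite. Section~\ref{sec:sdp} solves the basic SDP on instances of bounded degree, and Section~\ref{sec:round} rounds the solution. Section~\ref{sec:degree} removes the degree bound. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:sat} in Section~\ref{sec:sat}.

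\section{Preliminaries}\label{sec:prelim}

For matrices, $\ip AB=\sum_{ij}A_{ij}B_{ij}$, the norm $\|A\|$ is the operator norm, and $\|A\|_1=\sum_{ij}|A_{ij}|$. For vectors, $\|\cdot\|$ is the Euclidean norm.

Throughout, the predicates in $\cF$ have alphabet $[q]$ and arity at most $k$. Negated variables are modeled by including the corresponding predicates in $\cF$. An instance $\Psi$ is a list of $m\ge1$ constraints, possibly with repetitions. A constraint $e$ applies a predicate $f_e\in\cF$ to a tuple of distinct variables, and we write $v\in e$ for these variables. Variables that occur nowhere are ignored, so $n\le km$. The \emph{degree} of $\Psi$ is the largest number of constraints containing one variable. We write $\val_\Psi(\sigma)$ for the fraction of constraints satisfied by $\sigma$, and $\val_\Psi$ for its maximum. The assignment $\sigma$ is $\alpha$-approximate if $\val_\Psi(\sigma)\ge\alpha\cdot\val_\Psi$. The symbol $\Exp_e$ denotes the average over constraints.

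\subsection{The basic SDP}

Let $\mu$ be a distribution over assignments $x$ to the variables of $e$. We write $f_e(\mu)=\Exp_{x\sim\mu}f_e(x)$, and we let $\chi(\mu)$ be the matrix
\[
\chi(\mu)_{(v,a),(w,b)}=\Pr_{x\sim\mu}[x_v=a\text{ and }x_w=b]\qquad(v,w\in e,\ a,b\in[q]).
\]
We write $\chi(x)$ when $\mu$ is concentrated on $x$. For a matrix $X$ indexed by all pairs $(v,a)$, let $X_e$ be its principal submatrix on the pairs with $v\in e$.

\begin{definition}[Basic SDP]
A \emph{solution} for $\Psi$ consists of a unit vector $u_0$, vectors $u_{v,a}$ with Gram matrix $X$, and a distribution $\mu_e$ for each constraint, such that
\[
X_e=\chi(\mu_e)\qquad\text{and}\qquad\ip{u_0}{u_{v,a}}=\Pr_{x\sim\mu_e}[x_v=a]\quad\text{for all $e$, $v\in e$, $a\in[q]$.}
\]
Its value is $\Exp_ef_e(\mu_e)$, and $\sdp_\Psi\ge\val_\Psi$ is the maximum value. The \emph{integrality ratio} and the \emph{gap curve} are
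\[
\alpha_\cF=\inf\{\val_\Psi/\sdp_\Psi:\sdp_\Psi>0\}\qquad\text{and}\qquad g_\cF(c)=\inf\{\val_\Psi:\sdp_\Psi\ge c\}.
\]
\end{definition}

The function $g_\cF$ is nondecreasing, and $g_\cF(c)\ge\alpha_\cF\cdot c$. The next theorem is used only for the hardness halves of our statements.

\begin{theorem}[\cite{Rag08}]\label{thm:rag}
Assume the UGC. For all $c$ and $\eps>0$ with $g_\cF(c)+\eps<c-\eps$, it is NP-hard to distinguish $\val_\Psi\ge c-\eps$ from $\val_\Psi\le g_\cF(c)+\eps$. In particular, if $\alpha_\cF+\eps\le1$, an $(\alpha_\cF+\eps)$-approximation is NP-hard.
\end{theorem}

\subsection{Logarithmic space}

A composition of a constant number of logarithmic-space maps is computable in logarithmic space. We may therefore describe an algorithm as a constant number of stages, each writing an output of polynomial length. Rationals are written as pairs of binary integers, not necessarily coprime.

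\begin{proposition}[\cite{BC92,CDL01,HAB02}]\label{prop:formula}
Consider an arithmetic formula of depth $d$ and description length $L$, with binary gates $+,-,\times,\div$, rational leaves, and no division by zero. Its exact value can be computed in space $O(d+\log L)$.
\end{proposition}

We recall why this follows from the cited papers. Tracking numerators and denominators gives two integer formulas of depth at most $2d$. Ben-Or and Cleve~\cite{BC92} turn each into a program of length $2^{O(d)}$ on three registers. Its instructions are found by walking down the formula, so it can be run modulo any prime of $O(d+\log L)$ bits in the stated space. Conversion from Chinese remainder representation to binary takes logarithmic space~\cite{CDL01,HAB02}. In particular, we can add polynomially many rationals, and multiply and compare rationals, in logarithmic space.

For a constant $r$, polynomially many $r$-wise independent uniform strings of logarithmic length can be generated from a logarithmic seed, by evaluating a random polynomial of degree less than $r$ over a field of characteristic two. A logarithmic-space algorithm can try all seeds.

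Finally, we use the Margulis--Gabber--Galil expanders.

\begin{theorem}[{see \cite[Construction~8.1 and Theorem~8.2]{HLW06}}]\label{thm:expander}
For every $s\ge1$ there is an $8$-regular multigraph on $\mathbb Z_s^2$, whose neighbors are given by fixed affine maps, and whose normalized adjacency matrix has norm at most $5\sqrt2/8<0.9$ on vectors of mean zero.
\end{theorem}

\section{Semidefinite Programs in Logarithmic Space}\label{sec:sdp}

Section~\ref{sec:iteration} presents our main tool, an algorithm that maximizes a sparse linear function over positive semidefinite matrices with a relaxed bound on the diagonal. Section~\ref{sec:basic} applies it to the basic SDP.

\subsection{The damped power iteration}\label{sec:iteration}

Let $M$ be a symmetric $N\times N$ matrix with $\sum_j|M_{ij}|\le1/2$ for every $i$, and let $b$ be a positive integer. We analyze Algorithm~\ref{alg:power}.

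\begin{algorithm}[ht]
\caption{Damped power iteration}\label{alg:power}
\begin{algorithmic}[1]
\Statex \textbf{Input:} the matrix $M$ and the integer $b$.
\State Set $P=I+M$, $T=b^2\lceil\log_2(2b^2N)\rceil$, $U_0=b^{-2}I$, and $w_0(i)=1$ for all $i\in[N]$.
\For{$t=1,\dots,T$}
\State $w_t(i)=w_{t-1}(i)+\|\text{row $i$ of }PU_{t-1}\|^2$ for all $i\in[N]$.
\State $U_t=W_t^{-1}PU_{t-1}$, where $W_t=\Diag(w_t)$.
\EndFor
\Statex \textbf{Output:} the $N\times NT$ matrix $V=b\cdot[\,U_1\mid U_2\mid\dots\mid U_T\,]$.
\end{algorithmic}
\end{algorithm}

Note that $\frac12I\preceq P\preceq\frac32I$. We write
\[
X_t=U_tU_t^\top,\qquad S=\sum_{t=1}^TX_t,\qquad z_t(i)=1-\frac1{w_t(i)},\qquad z=z_T .
\]
Each $z_t(i)$ starts at $0$, is nondecreasing in $t$, and stays below $1$. The vector $z$ links the two sides of the analysis: if it is large then $S$ has a large value, and if it is small then no feasible matrix does. We postpone the proofs of the next three lemmas to Section~\ref{sec:lemmas}.

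\begin{lemma}\label{lem:primal}
We have $S_{ii}\le1$ for all $i$, and $\ip MS\ge\frac12\|z\|^2-\frac{3N}{4b^4}$.
\end{lemma}

\begin{lemma}\label{lem:dual}
Every $Z\succeq0$ with diagonal entries at most $1$ satisfies $\ip MZ\le3\sum_iz(i)+\frac N{b^2}$.
\end{lemma}

\begin{lemma}\label{lem:space}
If $b$ and $\Delta$ are constants, and $M$ is rational with at most $\Delta$ nonzero entries per row, then $V$ is computable in logarithmic space.
\end{lemma}

\begin{theorem}[Logarithmic-space oracle]\label{thm:oracle}
Fix positive integers $b$ and $\Delta$. Let $M$ be a symmetric rational $N\times N$ matrix, each of whose rows has at most $\Delta$ nonzero entries and absolute sum at most $1/2$. In logarithmic space one can compute a rational matrix $V$ such that $X=VV^\top$ satisfies
\begin{enumerate}
\item[(i)] $X_{ii}\le b^2$ for all $i$, and
\item[(ii)] $\ip MX\ge\ip MZ-7N/b^2$ for every $Z\succeq0$ with diagonal entries at most $1$.
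\end{enumerate}
\end{theorem}

\begin{proof}
Run Algorithm~\ref{alg:power}, which takes logarithmic space by Lemma~\ref{lem:space}. Then $X=b^2S$, and (i) follows from Lemma~\ref{lem:primal}. For (ii), note that $\frac{b^2}2y^2\ge3y-\frac9{2b^2}$ for all real $y$. By Lemmas~\ref{lem:primal} and~\ref{lem:dual},
\[
\ip MX\ge\frac{b^2}2\|z\|^2-\frac{3N}{4b^2}\ge3\sum_iz(i)-\frac{21N}{4b^2}\ge\ip MZ-\frac{7N}{b^2}.\qedhere
\]
\end{proof}

\subsubsection{Proofs of Lemmas~\ref{lem:primal}, \ref{lem:dual}, and~\ref{lem:space}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:primal}]
Fix $i$ and drop it from $w_t(i)$ and $z_t(i)$. The definition of the weights gives $(X_t)_{ii}=(w_t-w_{t-1})/w_t^2$. Also $z_t-z_{t-1}=(w_t-w_{t-1})/(w_tw_{t-1})$. Since $1\le w_{t-1}\le w_t$, we get $(X_t)_{ii}\le z_t-z_{t-1}$, and so $S_{ii}\le z_T\le1$. We also get
\begin{equation}\label{eq:pay}
(w_t-1)(X_t)_{ii}=z_t\cdot\frac{w_t-w_{t-1}}{w_t}\ge z_t(z_t-z_{t-1})\ge\frac{z_t^2-z_{t-1}^2}2 .
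\end{equation}

Let $E_t=\ip P{X_t}=\tr(U_t^\top PU_t)\ge0$. We have $W_tU_t=PU_{t-1}$, and $\tr\big((U_t-U_{t-1})^\top P(U_t-U_{t-1})\big)\ge0$. Hence
\[
\ip{W_t}{X_t}=\tr(U_t^\top PU_{t-1})\le\frac{E_t+E_{t-1}}2 .
\]
As $M=(W_t-I)+P-W_t$, it follows that
\[
\ip M{X_t}=\ip{W_t-I}{X_t}+E_t-\ip{W_t}{X_t}\ge\ip{W_t-I}{X_t}+\frac{E_t-E_{t-1}}2 .
\]
Sum over $t$ and apply~\eqref{eq:pay} to every $i$. Both sums telescope, and we obtain $\ip MS\ge\frac12\|z\|^2-\frac12E_0$. Finally, $E_0=b^{-4}\tr P\le\frac32N/b^4$.
\end{proof}

The proof of Lemma~\ref{lem:dual} rests on the following claim, which is where monotonicity is used.

\begin{claim}\label{claim:monotone}
Let $Q_1\succeq Q_2\succeq\dots\succeq Q_T\succ0$, and let $\lambda$ be the largest eigenvalue of $Q_T$. Then $\|Q_T\cdots Q_1\|\ge\lambda^T$.
\end{claim}

\begin{proof}
Let $Q\succ0$ and let $x\ne0$ satisfy $x^\top Qx\ge\lambda\|x\|^2$. By Cauchy--Schwarz, the moments $m_j=x^\top Q^jx$ satisfy $m_3/m_2\ge m_2/m_1\ge m_1/m_0\ge\lambda$. Thus $y=Qx$ satisfies $\|y\|\ge\lambda\|x\|$ and $y^\top Qy\ge\lambda\|y\|^2$. The last inequality remains true when $Q$ is replaced by any $Q'\succeq Q$.

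Start from a top eigenvector of $Q_T$ and apply $Q_T,Q_{T-1},\dots,Q_1$ in this order. By induction, each step multiplies the length by at least $\lambda$. So $\|Q_1\cdots Q_T\|\ge\lambda^T$, and the claim follows by transposing.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
Let $Q_t=P^{1/2}W_t^{-1}P^{1/2}$. The weights never decrease, so $Q_1\succeq\dots\succeq Q_T\succ0$. Moreover $P^{1/2}U_t=Q_tP^{1/2}U_{t-1}$, and therefore
\[
Q_T\cdots Q_1=b^2P^{1/2}U_TP^{-1/2}.
\]
By Lemma~\ref{lem:primal}, $\|U_T\|^2\le\tr X_T\le N$. So Claim~\ref{claim:monotone} shows that the largest eigenvalue $\lambda$ of $Q_T$ satisfies $\lambda^T\le b^2\sqrt{3N}\le2b^2N$. By the choice of $T$, we get $\lambda\le2^{1/b^2}\le1+b^{-2}$.

Let $D=W_T^{-1/2}$. The matrices $DPD$ and $Q_T$ have the same eigenvalues, so $\ip{DPD}Z\le(1+b^{-2})\tr Z$. Next, $1\ge D_{ii}=\sqrt{1-z(i)}\ge1-z(i)$ and $|Z_{ij}|\le1$. Since the rows of $P$ have absolute sum at most $3/2$,
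\[
\ip{P-DPD}Z\le\sum_{i,j}|P_{ij}|\,(1-D_{ii}D_{jj})\le\sum_{i,j}|P_{ij}|\,(z(i)+z(j))\le3\sum_iz(i).
\]
Adding the two bounds gives $\ip MZ=\ip PZ-\tr Z\le3\sum_iz(i)+b^{-2}\tr Z$, and $\tr Z\le N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:space}]
Computing a row norm directly would need a sum of $N$ terms, so we read it off the Gram matrix instead. With $A_t=PX_{t-1}P$ and $X_0=b^{-4}I$, we have
\begin{align*}
(A_t)_{ij}&=\sum_{i',j'}P_{ii'}P_{jj'}(X_{t-1})_{i'j'}, & w_t(i)&=w_{t-1}(i)+(A_t)_{ii},\\
(X_t)_{ij}&=\frac{(A_t)_{ij}}{w_t(i)\,w_t(j)}, & (U_t)_{ij}&=\frac1{w_t(i)}\sum_{i'}P_{ii'}(U_{t-1})_{i'j}.
\end{align*}
After omitting the zero entries of $P$, each sum has at most $(\Delta+1)^2$ terms. So each quantity at time $t$ is given by a formula of constant size in entries of $P$ and quantities at time $t-1$. Unfolding the recursion expresses $(U_t)_{ij}$ as a formula of depth $O(T)=O(\log N)$. All divisions are by numbers that are at least $1$.

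This formula can be written out in logarithmic space. We traverse it depth-first, storing only the path from the root to the current node, which takes $O(1)$ bits per level. To learn which quantity the current node represents, we walk down this path from the root. During the walk we keep only the current triple $(t,i,j)$ and a constant number of further bits, and we look up the nonzero entries of $P$ in the input. Proposition~\ref{prop:formula} now evaluates the formula. We do this for each entry of $V$ in turn.
\end{proof}

\subsection{Algorithm for the basic SDP}\label{sec:basic}

We now find a nearly feasible and nearly optimal solution of the basic SDP. The vector $u_0$ would interact with every variable and destroy sparsity, so we leave it out. Lemma~\ref{lem:robust} will restore it.

\begin{theorem}\label{thm:solve}
Fix $\Delta$ and $\gamma\in(0,1)$. Given an instance $\Psi$ of degree at most $\Delta$, one can compute in logarithmic space rational vectors $u_{v,a}$ whose Gram matrix $X$ has the following property. There are distributions $\mu_e$ with
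\[
\Exp_ef_e(\mu_e)\ge\sdp_\Psi-\gamma\qquad\text{and}\qquad\Exp_e\|X_e-\chi(\mu_e)\|_1\le\gamma .
\]
\end{theorem}

\begin{proof}
Choose integer constants, in this order, with
\[
\Lambda\ge2/\gamma,\qquad\rho=2\Delta kq\Lambda,\qquad b^2\ge14\rho kq/\gamma,\qquad h\ge(kq)^2(\Lambda^2+4b^4)/\gamma .
\]
Algorithm~\ref{alg:sdp} keeps a symmetric matrix $B_e$ of Lagrange multipliers for each constraint, indexed like $X_e$.

\begin{algorithm}[ht]
\caption{Approximate solution of the basic SDP}\label{alg:sdp}
\begin{algorithmic}[1]
\Statex \textbf{Input:} an instance $\Psi$ of degree at most $\Delta$.
\State Set $B_e^1=0$ for every $e$.
\For{$r=1,\dots,h^2$}
\State Let $M^r=\sum_eB_e^r$, where each $B^r_e$ is padded with zeros.
\State Apply Theorem~\ref{thm:oracle} to $M^r/\rho$, obtaining $V^r$ and $X^r=V^r(V^r)^\top$.
\State For every $e$, let $x_e^r$ maximize $f_e(x)-\ip{B_e^r}{\chi(x)}$, and let $G_e^r=X_e^r-\chi(x_e^r)$.
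\State For every $e$, let $B_e^{r+1}$ be $B_e^r-G_e^r/h$ with each entry clipped to $[-\Lambda,\Lambda]$.
\EndFor
\Statex \textbf{Output:} the rows of $\frac1h[\,V^1\mid\dots\mid V^{h^2}\,]$.
\end{algorithmic}
\end{algorithm}

The matrix $M^r$ has $N=qn\le kqm$ rows. Each has at most $\Delta kq$ nonzero entries and absolute sum at most $\rho/2$, so Theorem~\ref{thm:oracle} applies. There are constantly many rounds, each computable in logarithmic space, so the whole algorithm runs in logarithmic space. The Gram matrix $X$ of the output is the average of the $X^r$. Let $\mu_e$ be the distribution of $x_e^r$ for a uniformly random round $r$.

\paragraph{(i) Every round has a large payoff.}
Let $X^*$ and $\mu_e^*$ come from an optimal solution. The diagonal entries of $X^*$ are probabilities, so Theorem~\ref{thm:oracle} gives
\[
\sum_e\ip{B_e^r}{X_e^r}=\ip{M^r}{X^r}\ge\ip{M^r}{X^*}-\frac{7\rho N}{b^2}\ge\sum_e\ip{B_e^r}{\chi(\mu_e^*)}-\frac{\gamma m}2 .
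\]
By the choice of $x_e^r$, we have $f_e(x_e^r)-\ip{B_e^r}{\chi(x_e^r)}\ge f_e(\mu_e^*)-\ip{B_e^r}{\chi(\mu_e^*)}$. Together these give
\begin{equation}\label{eq:payoff}
\Exp_e\big[f_e(x_e^r)+\ip{B_e^r}{G_e^r}\big]\ge\sdp_\Psi-\gamma/2 .
\end{equation}

\paragraph{(ii) The multipliers detect violations.}
This is the regret bound for projected gradient descent~\cite{Zin03}. Fix $e$ and one matrix position, and let $\beta_r$ and $y_r$ be the entries of $B_e^r$ and $G_e^r$ there. By Theorem~\ref{thm:oracle}(i), $|y_r|\le2b^2$. For every $\beta\in[-\Lambda,\Lambda]$, clipping does not increase the distance to $\beta$, so
\[
(\beta_{r+1}-\beta)^2\le(\beta_r-\beta)^2-\frac2h(\beta_r-\beta)y_r+\frac{4b^4}{h^2}.
\]
Summing over the $h^2$ rounds gives $\Exp_r(\beta_r-\beta)y_r\le(\Lambda^2+4b^4)/(2h)$. Take $\beta=\pm\Lambda$ with sign opposite to that of $\Exp_ry_r$, and sum over the at most $(kq)^2$ positions. Since $\Exp_rG_e^r=X_e-\chi(\mu_e)$, we get
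\[
\Exp_r\ip{B_e^r}{G_e^r}\le-\Lambda\|X_e-\chi(\mu_e)\|_1+\gamma/2 .
\]

Averaging~\eqref{eq:payoff} over $r$ now yields
\[
\Exp_ef_e(\mu_e)-\Lambda\Exp_e\|X_e-\chi(\mu_e)\|_1\ge\sdp_\Psi-\gamma .
\]
The first inequality of the theorem follows at once. The second follows because $f_e\le1$ and $(1+\gamma)/\Lambda\le\gamma$.
\end{proof}

\section{From Vectors to Assignments}\label{sec:round}

We follow the folding method of Raghavendra and Steurer~\cite{RS09}. In this section, $O(\cdot)$ hides factors that depend only on $k$ and $q$. The following lemma is a version of their robustness theorem that does not assume a vector $u_0$. We prove it in Section~\ref{sec:robust}.

\begin{lemma}\label{lem:robust}
Let $\Phi$ be an instance. Suppose that vectors $u_{v,a}$ with Gram matrix $X$, and distributions $\mu_e$, are such that every entry of every $X_e-\chi(\mu_e)$ is at most $\delta$ in absolute value. Then $\sdp_\Phi\ge\Exp_ef_e(\mu_e)-O(\delta)$.
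\end{lemma}

\begin{theorem}\label{thm:bounded}
Fix $\Delta$ and $\eps>0$. Given an instance $\Psi$ of degree at most $\Delta$, one can compute in logarithmic space an assignment $\sigma$ with $\val_\Psi(\sigma)\ge g_\cF(\sdp_\Psi-\eps)-\eps$.
\end{theorem}

\begin{proof}
Let $\xi<1/3$ be a small constant with $1/\xi$ an integer, and let $d\ge8(kq)^2/\xi^3$ be a constant perfect square. The algorithm has three stages.
\begin{enumerate}
\item Compute vectors $u_{v,a}$ by Theorem~\ref{thm:solve} with $\gamma=\xi^2$.
\item From a logarithmic seed, generate a matrix $R$ with $d$ rows and $4$-wise independent uniform $\pm1$ entries. Also generate pairwise independent uniform colors $\kappa(v)$ from a set of constant size at least $k^2/\xi$. Let $\tilde u_{v,a}=Ru_{v,a}/\sqrt d$. Obtain $\hat u_{v,a}$ by moving each coordinate of $\tilde u_{v,a}$ to the nearest point of $\frac\xi{5\sqrt d}\mathbb Z\cap[-2,2]$. The \emph{label} of $v$ is $(\kappa(v),\hat u_{v,1},\dots,\hat u_{v,q})$.
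\item Every map from labels to $[q]$ defines an assignment. Try all seeds and all such maps, and output the best assignment.
\end{enumerate}
There are constantly many labels, so this takes logarithmic space.

For the analysis, let $\mu_e$ be the distributions from Theorem~\ref{thm:solve}. Call a constraint $e$ \emph{good} if
\begin{enumerate}
\item[(a)] $\|X_e-\chi(\mu_e)\|_1\le\xi$;
\item[(b)] $|\ip{\tilde u_{v,a}}{\tilde u_{w,b}}-\ip{u_{v,a}}{u_{w,b}}|\le\xi$ for all $v,w\in e$ and $a,b\in[q]$; and
\item[(c)] the variables of $e$ have distinct colors.
\end{enumerate}
By Markov's inequality, (a) fails for at most a $\xi$ fraction of the constraints. If (a) holds, the vectors of $e$ have squared length at most $2$. By $4$-wise independence, $\ip{Ru}{Ru'}/d$ has mean $\ip u{u'}$ and variance at most $2\|u\|^2\|u'\|^2/d$, as in~\cite{AMS99}. So by Chebyshev's inequality (b) then fails with probability at most $8(kq)^2/(d\xi^2)\le\xi$. Condition (c) fails with probability at most $\xi$. Fix a seed for which at most a $3\xi$ fraction of the constraints are not good.

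In a good constraint the vectors $\tilde u_{v,a}$ have length at most $2$. Rounding moves each by at most $\xi/5$, and so changes their inner products by at most $\xi$. Hence the Gram matrix of the vectors $\hat u_{v,a}$ with $v\in e$ is within $3\xi$ of $\chi(\mu_e)$ in every entry.

Let $\Phi$ consist of the good constraints, with every variable replaced by its label. By (c), this is an instance of $\mcsp(\cF)$. A label determines its vectors $\hat u_{v,a}$, so Lemma~\ref{lem:robust} applies to $\Phi$ and gives
\[
\sdp_\Phi\ge\Exp_{e\text{ good}}f_e(\mu_e)-O(\xi)\ge\sdp_\Psi-O(\xi).
\]
For small enough $\xi$ this implies $\val_\Phi\ge g_\cF(\sdp_\Psi-\eps)$. An optimal assignment for $\Phi$ is one of the maps tried in stage~3, and it satisfies at least a $(1-3\xi)\val_\Phi\ge\val_\Phi-\eps$ fraction of the constraints of $\Psi$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:robust}}\label{sec:robust}

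We repair the given data and mix in a little of the uniform distribution. Let $\theta=C\delta$ for a large constant $C=C(k,q)$. We may assume $\theta\le1$, since otherwise the lemma is trivial.

For each variable $v$, let $p_v$ be the marginal of $\mu_e$ on $v$ for one fixed constraint $e$ containing $v$. The marginal in any other constraint is within $2\delta$ of $p_v$ in each entry, as both are within $\delta$ of $\|u_{v,a}\|^2$. Define
\[
c_{v,a}=u_{v,a}-p_v(a)\sum_{a'}u_{v,a'},\qquad\text{so that}\qquad\sum_ac_{v,a}=0 .
\]
For $v,w\in e$, the product $\ip{c_{v,a}}{c_{w,b}}$ is a linear form in the entries of $X_e$ with bounded coefficients. On $\chi(\mu_e)$, the same form equals $\Exp_{x\sim\mu_e}(\mathbf 1[x_v=a]-p_v(a))(\mathbf 1[x_w=b]-p_w(b))$. Therefore
\begin{equation}\label{eq:cov}
p_v(a)p_w(b)+\ip{c_{v,a}}{c_{w,b}}=\chi(\mu_e)_{(v,a),(w,b)}\pm O(\delta).
\end{equation}

\paragraph{The vectors.}
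Let $p'_v=(1-\theta)p_v+\theta/q$. Define a symmetric matrix $Y$, indexed by $0$ and the pairs $(v,a)$, as follows. Set $Y_{00}=1$ and $Y_{0,(v,a)}=p'_v(a)$. Let the diagonal block of $v$ be $\Diag(p'_v)$. For $v\ne w$, set
\[
Y_{(v,a),(w,b)}=(1-\theta)\big(p_v(a)p_w(b)+\ip{c_{v,a}}{c_{w,b}}\big)+\theta/q^2 .
\]
Let $\hat p$ and $\hat r$ be the vectors with entry $1$ at index $0$, and with entries $p_v(a)$ and $1/q$ respectively at $(v,a)$. Let $K$ be the Gram matrix of the $c_{v,a}$, with a zero row and column at index $0$, and let $K_v$ be its diagonal block at $v$. Then $Y$ is the sum of the positive semidefinite matrix $(1-\theta)(\hat p\hat p^\top+K)+\theta\hat r\hat r^\top$ and a block diagonal matrix with blocks
\[
H_v=(1-\theta)\big(\Diag(p_v)-p_vp_v^\top-K_v\big)+\theta\big(I/q-J/q^2\big),
\]
where $J$ is the all-ones matrix. Both terms of $H_v$ vanish on the all-ones vector. On its orthogonal complement the second term is $(\theta/q)I$, while the first has norm $O(\delta)$ by~\eqref{eq:cov}. So $H_v\succeq0$ for large $C$, and $Y$ is the Gram matrix of some vectors $u'_0,u'_{v,a}$.

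\paragraph{The distributions.}
Fix a constraint $e$ of arity $\ell$, and let $\nu=(1-\theta)\mu_e+\theta\cdot\mathrm{Unif}([q]^\ell)$. For distinct $v,w\in e$, consider the errors
\[
\zeta_v(a)=p'_v(a)-\Pr_\nu[x_v=a],\qquad\zeta_{vw}(a,b)=Y_{(v,a),(w,b)}-\Pr_\nu[x_v=a,\,x_w=b].
\]
They are $O(\delta)$, with a constant independent of $C$. They satisfy $\sum_a\zeta_v(a)=0$. Because $\sum_bc_{w,b}=0$, they also satisfy $\sum_b\zeta_{vw}(a,b)=\zeta_v(a)$, and symmetrically in $w$. Let
\[
\varphi(x)=q^{-\ell}\Big(\sum_{v\in e}q\,\zeta_v(x_v)+\sum_{\{v,w\}\subseteq e}\big(q^2\zeta_{vw}(x_v,x_w)-q\,\zeta_v(x_v)-q\,\zeta_w(x_w)\big)\Big).
\]
Each summand has mean zero in each of the variables it involves. So $\varphi$ has total mass $0$, and its marginals on single variables and on pairs are $\zeta_v$ and $\zeta_{vw}$. We have $|\varphi|=O(\delta)$ and $\nu\ge\theta q^{-k}$ pointwise. Thus, for large $C$, $\mu'_e=\nu+\varphi$ is a probability distribution with marginals $p'_v$ and with $\chi(\mu'_e)=Y_e$.

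The vectors $u'_0,u'_{v,a}$ and the distributions $\mu'_e$ form a solution of the basic SDP, and $f_e(\mu'_e)\ge f_e(\mu_e)-O(\delta)$ for every $e$.\qed

\section{From Arbitrary Degree to Bounded Degree}\label{sec:degree}

\begin{lemma}\label{lem:degree}
For every $\eps>0$ there are a constant $\Delta$ and a logarithmic-space map from instances $\Psi$ to instances $\Psi'$ of degree at most $\Delta$, such that
\begin{enumerate}
\item[(i)] $\sdp_{\Psi'}\ge\sdp_\Psi$, and
\item[(ii)] from $\Psi$ and an assignment $\sigma'$ for $\Psi'$, one can compute in logarithmic space an assignment $\sigma$ with $\val_\Psi(\sigma)\ge\val_{\Psi'}(\sigma')-\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a constant $\ell$ so that $\lambda=0.9^\ell$ satisfies $3k\sqrt q\,\lambda\le\eps$, and let $D=8^\ell$. Replace a variable $v$ with $d_v$ occurrences by a set of copies $C_v=\mathbb Z_s^2$, where $s=\lceil\sqrt{d_v}\rceil$. Then $d_v\le|C_v|\le4d_v$. Put on $C_v$ the $\ell$-th power of the graph from Theorem~\ref{thm:expander}, which is $D$-regular. Give the $j$-th occurrence of $v$ the list of the $D$ neighbors of the $j$-th element of $C_v$, counted with multiplicity.

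For each constraint $e$ and each $(i_1,\dots,i_k)\in[D]^k$, create a constraint with predicate $f_e$. Its $j$-th variable is entry $i_j$ in the list of the $j$-th occurrence in $e$, and indices beyond the arity of $e$ are ignored. This defines $\Psi'$ in logarithmic space. A copy fills at most $D$ list positions, so the degree is at most $\Delta=D^k$.

For (i), give each copy the vectors of its variable, and give each new constraint the distribution of the constraint it came from.

For (ii), extend $\sigma'$ by a fixed value to the copies that occur in no constraint. Let $p_v$ be the distribution of the values of $\sigma'$ on $C_v$, and let $p_{e,v}$ be their distribution on the list of the occurrence of $v$ in $e$. Then
\[
\val_{\Psi'}(\sigma')=\Exp_ef_e\Big(\bigotimes_{v\in e}p_{e,v}\Big).
\]
Apply the expansion bound to the indicator vector of each value $a\in[q]$ on $C_v$, and sum over $a$. This gives $\sum_{e\ni v}\|p_{e,v}-p_v\|^2\le\lambda^2|C_v|\le4\lambda^2d_v$. By Cauchy--Schwarz, the average of $\|p_{e,v}-p_v\|_1$ over all occurrences is at most $2\sqrt q\,\lambda$. There are at most $km$ occurrences, so
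\[
\Exp_ef_e\Big(\bigotimes_{v\in e}p_v\Big)\ge\val_{\Psi'}(\sigma')-2k\sqrt q\,\lambda .
\]
Now draw $k$-wise independent uniform integers $y_v\in\{0,\dots,2^j-1\}$, where $2^j\ge4m/\lambda$ and $j=O(\log m)$. Let $\sigma(v)$ be the value of copy number $y_v\bmod|C_v|$. The distribution of $\sigma(v)$ is within total variation distance $\lambda$ of $p_v$, and the values inside one constraint are independent. So the expected value of $\sigma$ is at least $\val_{\Psi'}(\sigma')-3k\sqrt q\,\lambda$. We try all seeds and keep the best.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first prove the stronger statement for the gap curve.

\begin{theorem}\label{thm:curve}
For every $\cF$ and $\eps>0$, there is a deterministic logarithmic-space algorithm that, given an instance $\Psi$ of $\mcsp(\cF)$, outputs an assignment $\sigma$ with
\[
\val_\Psi(\sigma)\ge g_\cF(\sdp_\Psi-\eps)-\eps .
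\]
\end{theorem}

\begin{proof}
Compute $\Psi'$ by Lemma~\ref{lem:degree}, and an assignment $\sigma'$ for it by Theorem~\ref{thm:bounded}, both with error $\eps/2$. Since $g_\cF$ is nondecreasing and $\sdp_{\Psi'}\ge\sdp_\Psi$, we have $\val_{\Psi'}(\sigma')\ge g_\cF(\sdp_\Psi-\eps)-\eps/2$. Convert $\sigma'$ into $\sigma$ by Lemma~\ref{lem:degree}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:dichotomy}]
Delete the constraints whose predicate is identically zero. This does not affect approximation ratios, and if nothing remains then any assignment is optimal. A uniformly random assignment now shows that $\val_\Psi\ge q^{-k}$. Apply Theorem~\ref{thm:curve} with error $\eps'=\eps q^{-k}/2$. Using $g_\cF(c)\ge\alpha_\cF\cdot c$, we get
\[
\val_\Psi(\sigma)\ge\alpha_\cF(\sdp_\Psi-\eps')-\eps'\ge\alpha_\cF\cdot\val_\Psi-2\eps'\ge(\alpha_\cF-\eps)\val_\Psi .
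\]
The corollary follows from this and Theorem~\ref{thm:rag}.
\end{proof}

\begin{corollary}\label{cor:gap}
Fix $0<s<c\le1$, and consider the problem of distinguishing $\val_\Psi\ge c$ from $\val_\Psi\le s$. If $s<g_\cF(c-\eps)$ for some $\eps>0$, the problem is in logarithmic space. If $s>g_\cF(c+\eps)$ for some $\eps>0$, it is NP-hard under the UGC.
\end{corollary}

\begin{proof}
In the first case, run Theorem~\ref{thm:curve} with an error smaller than both $\eps$ and $g_\cF(c-\eps)-s$, and test whether the value of the output exceeds $s$. In the second case, apply Theorem~\ref{thm:rag} at the point $c+\eps$ with a small enough error.
\end{proof}

The loss of $\eps$ in Theorem~\ref{thm:curve} cannot be removed unless $\mathsf L=\mathsf P$. For Horn clauses of length at most three we have $g_\cF(1)=1$, so an algorithm without the loss would decide a $\mathsf P$-complete problem.

\section{A tight approximation algorithm for \texorpdfstring{\msat{}}{Max-SAT}}\label{sec:sat}

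\begin{proof}[Proof of Theorem~\ref{thm:sat}]
For hardness, choose $k$ with $\alpha_k<\alpha_\infty+\eps$ and apply Theorem~\ref{thm:rag} to clauses of length at most $k$.

For the algorithm, remove repeated literals and set aside the clauses that contain both a variable and its negation. Let $\theta\le\eps/2$ be a negative power of two, and let $k=\theta^{-2}$. Call a clause \emph{short} if it has at most $k$ literals, and \emph{long} otherwise. Let $A$ be the largest number of short clauses that can be satisfied together, and let $B$ be the number of long clauses. The optimum is at most $A+B$.

By Theorem~\ref{thm:main}, we can find an assignment $\sigma$ that satisfies at least $(\alpha_\infty-\theta)A$ short clauses. Flip each variable with probability $\theta$, pairwise independently. A clause satisfied by $\sigma$ has a true literal, so it stays satisfied with probability at least $1-\theta$. Now take a clause of length $\ell>k$ that $\sigma$ does not satisfy. The number of its flipped variables has mean $\theta\ell$ and variance at most $\theta\ell$. By Chebyshev's inequality, this number is zero with probability at most $1/(\theta\ell)\le\theta$. So the expected number of satisfied clauses is at least
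\[
(1-\theta)\big((\alpha_\infty-\theta)A+B\big)\ge(\alpha_\infty-\eps)(A+B).
\]
Trying all seeds finds such an assignment in logarithmic space.
\end{proof}

\section*{Open Questions}

The number of passes made by our algorithm is a polynomial whose degree grows as $\eps\to0$. Can the SDP ratio be reached in space $O(\log n)$ with $n^{C}$ passes, for a constant $C$ that does not depend on $\eps$?

Our degree reduction changes the objective by an additive error, so it does not apply to problems with hard constraints. Can \textsf{Vertex Cover} in general graphs be $(2+\eps)$-approximated in logarithmic space? It would also be interesting to extend Theorem~\ref{thm:solve} to constant levels of the Lasserre hierarchy, which are used for problems with global constraints such as \textsf{Max-Bisection}.

\end{document}
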